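\documentclass{amsart}
\usepackage{amssymb,amsmath,enumerate}

\newcommand{\codepth}{\operatorname{codepth}}
\newcommand{\edim}{\operatorname{edim}}
\newcommand{\depth}{\operatorname{depth}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\chr}{\operatorname{char}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\HH}{\operatorname{H}}
\newcommand{\lf}{\otimes^{\mathbf L}}
\newcommand{\rh}{{\mathbf R}\!\Hom}
\newcommand{\dd}{\partial}
\newcommand{\sd}{{\mathsf d}}
\newcommand{\BZ}{{\mathbb Z}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fn}{{\mathfrak n}}
\newcommand{\bsf}{{\boldsymbol f}}

\theoremstyle{remark}
\newtheorem{step}{Step}
\newtheorem*{Conjecture}{Conjecture}

\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
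\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{chunk}[theorem]{}
\numberwithin{equation}{theorem}

\begin{document}

\title[The commutative Tachikawa conjecture]{The commutative Tachikawa conjecture\\ in residue characteristic two\\ and in codepth four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(R,\fm,k)$ be a commutative noetherian local ring with a dualizing complex $D$. Avramov, Buchweitz, and \c Sega conjectured that $R$ is Gorenstein when $\Ext^i_R(D,R)$ vanishes for all $i>0$. We prove this for every $R$ with $\chr k=2$, from an explicit finite number of vanishing modules, and show that all local rings of residue characteristic $2$ are Tor-persistent. In arbitrary characteristic we prove the conjecture when $R$ has codepth at most $4$, and when $\fm^4$ lies in an ideal generated by a regular sequence.
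\end{abstract}

\maketitle

\section*{Introduction}

Throughout, $(R,\fm,k)$ is a commutative noetherian local ring, $\edim R$ is its embedding dimension, and $\codepth R=\edim R-\depth R$. Statements that involve $D$ assume that $R$ has a dualizing complex $D$, normalized to have its lowest nonzero homology in degree $0$. Avramov, Buchweitz, and \c Sega \cite{ABS} proposed the following commutative form of a conjecture of Tachikawa \cite{Ta}.

\begin{Conjecture}
The vanishing of $\Ext^i_R(D,R)$ for every $i>0$ forces $R$ to be Gorenstein.
\end{Conjecture}

We show that $R$ is Gorenstein in each of the following situations.
\begin{enumerate}[\rm\text{Section} 1.]
\item[\rm Section \ref{Two}.]
$\chr k=2$, and $\Ext^i_R(D,R)=0$ for $\edim R+\codepth R+2$ consecutive positive values of $i$.
\item[\rm Section \ref{Small}.]
$\codepth R\le4$, and $\Ext^i_R(D,R)=0$ for all $i\gg0$.
\item[\rm Section \ref{Small}.]
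$\fm^4\subseteq(\bsf)$ for some $R$-regular sequence $\bsf$, and $\Ext^i_R(D,R)=0$ for all $i\gg0$.
\end{enumerate}

The first result settles the conjecture in residue characteristic $2$, mixed characteristic included, with no other restriction on $R$. It comes from a theorem about arbitrary modules: if $\chr k=2$ and $M$ is a finite $R$-module with $\Tor^R_i(M,M)=0$ for $i\gg0$, then $M$ has finite projective dimension. Rings with this property are called \emph{Tor-persistent} by Avramov, Iyengar, Nasseh, and Sather-Wagstaff \cite{AINS}, who ask whether every ring has it. When $\chr k\ne2$ we do not prove the conjecture in full.

Earlier results concern special classes of rings. Those of \cite{ABS} include generically Gorenstein rings, Golod rings, rings of codepth at most $3$, and rings with $\fm^3\subseteq(\bsf)$. Huneke, \c Sega, and Vraciu \cite{HSV} treat Cohen-Macaulay rings of type at most $2$. Lyle, Monta\~no, and Sather-Wagstaff \cite{LMS} treat positively graded algebras in characteristic other than $2$, a case that also follows from work of Zeng; they prove as well that rings with $\fm^3=0$ are Tor-persistent. In codepth $4$, Tor-persistence is established in \cite{AINS} for Gorenstein rings and, if $2$ is invertible, for Cohen-Macaulay almost complete intersections.

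It was asked in \cite{ABS} whether $\dim R+1$ consecutive vanishing modules suffice. B\"ohmler and Marczinzik \cite{BM} answered this in the negative, by means of a non-Gorenstein artinian $\mathbb Q$-algebra with $\fm^4=0$ and $\Ext^1_R(D,R)=0$. Thus the range $[1,\dim R+1]$, which is enough when $\fm^3\subseteq(\bsf)$ by \cite[5.1]{ABS}, is not enough for our third result.

All our proofs use the involution that interchanges the factors of $F\otimes_RF$, where $F$ is a minimal free resolution. When $\chr k=2$ we form its Tate construction. This is the classical tool of Smith theory, and was recently applied to rank conjectures by VandeBogert \cite{V}. The new point is that an associated spectral sequence can be computed on two models of the Koszul complex of $R$. The models give incompatible bounds on the differentials, which therefore vanish. When $\chr k\neq2$ we compare the two eigenspaces of the involution, as is done for graded rings in \cite{LMS}. The missing grading is recovered in Section \ref{Short} by excluding direct summands isomorphic to $k$, a device familiar from the study of rings with $\fm^3=0$, cf.\ \cite{Le}, \cite{HSV}.

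\section{Models of Koszul complexes}
\label{Models}

Set $c=\codepth R$ and $d=\depth R$, and let $K$ be the Koszul complex on a minimal generating set of $\fm$. A complex has \emph{finite homology} if its total homology is a finite module. DG algebras are nonnegatively graded and strictly commutative. The hypotheses and conclusions of our theorems are insensitive to completion, so in proofs we assume that $R$ is complete.

\begin{chunk}
\label{model}
Write $R=Q/I$, with $(Q,\fn,k)$ regular and $I\subseteq\fn^2$. Let $B=Q[X]\to R$ be a minimal model, cf.\ \cite[\S7.2]{Av}. It is a quasi-isomorphism of DG algebras, $B_0=Q$, each $B_e$ is finite free over $Q$, and the differential of $k[X]=k\otimes_QB$ takes values in $(X)^2$. If $K^Q$ is the Koszul complex of $Q$, then $B\otimes_QK^Q$ maps quasi-isomorphically to both $K$ and $k[X]$. In particular, $\HH_e(k[X])=0$ for $e>c$.

Choose a complement $L$ to the cycles in $k[X]_c$. The subcomplex of $k[X]$ generated by $L$ and $k[X]_{>c}$ is acyclic. It is an ideal, because $\dd(k[X]_1)=0$. Let $A$ be the residue DG algebra and set $\fa=A_{\ge1}$. We have
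\[
A_0=k,\qquad A_1\cong I/\fn I,\qquad A_{>c}=0,\qquad \dd(A_c)=0,\qquad \dd(\fa)\subseteq\fa^2,
\]
and there are quasi-isomorphisms of DG $B$-algebras
\begin{equation}
\label{zigzag}
K\longleftarrow B\otimes_QK^Q\longrightarrow A.
\end{equation}
\end{chunk}

\begin{chunk}
\label{resolution}
Let $M$ be an $R$-complex with finite homology and $\inf\HH(M)=0$. Choose a minimal semifree resolution $G$ of $M$ over $B$. Thus $G$ has a homogeneous $B$-basis with finitely many elements, say $b_i$, in each degree $i\ge0$ and none in negative degrees, and $\dd G\subseteq(\fn B+B_{\ge1})G$. The complex $R\otimes_BG$ is a minimal free resolution of $M$ over $R$, so $b_i=\rank_k\Tor^R_i(M,k)$.

For a DG $B$-algebra $S$ set $G_S=S\otimes_BG$. Tensoring with $G$ and applying $\Hom_B(G,-)$ preserve quasi-isomorphisms. Hence \eqref{zigzag} identifies the homology of
\[
G_A,\qquad G_A\otimes_AG_A,\qquad \Hom_A(G_A,G_A),\qquad \Hom_A(G_A,A)
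\]
with that of the tensor product of $K$ with, respectively,
\[
M,\qquad M\lf_RM,\qquad \rh_R(M,M),\qquad \rh_R(M,R).
\]
\end{chunk}

\begin{chunk}
\label{dualizing}
We use the following standard facts, cf.\ \cite[\S1, \S7]{ABS}. One has $R\simeq\rh_R(D,D)$ and $\sup\HH(D)=\dim R-d\le c$. The module $\Ext^n_R(k,D)$ is $k$ for $n=d$ and is zero otherwise. If $D$ has finite projective dimension, then $R$ is Gorenstein.
\end{chunk}

\begin{lemma}
\label{duality}
If $\HH_n(D\lf_RD\otimes_RK)\ne0$, then $\Ext^j_R(D,R)\neq0$ for some $j\in[n-c,n+d]$.

If $\Ext^j_R(D,R)=0$ for all $j\gg0$, then $\Tor^R_n(D,D)=0$ for all $n\gg0$.
\end{lemma}

\begin{proof}
Set $Y=D\lf_RD\otimes_RK$. Adjunction and \ref{dualizing} give
\[
\rh_R(Y,D)\simeq\Hom_R(K,\rh_R(D,R)).
\]
As $\fm\HH(Y)=0$, local duality shows that $\Ext^{n+d}_R(Y,D)$ is the Matlis dual of $\HH_n(Y)$. The right hand side has a finite filtration with subquotients $\Sigma^{-e}\rh_R(D,R)$, where $0\le e\le c+d$. This proves the first assertion. The second one follows, because $\Tor_n^R(D,D)\ne0$ implies $\HH_n(Y)\ne0$ by Nakayama's Lemma.
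\end{proof}

The next lemma is a form of a theorem of Wiebe \cite{Wi}: an artinian local ring whose maximal ideal has a nonzero zeroth Fitting ideal is a complete intersection.

\begin{lemma}
\label{wiebe}
If $c\ge1$ and $\HH_1(K)^c\ne0$, then $R$ is a complete intersection.
\end{lemma}

\begin{proof}
Factoring out a regular element of $\fm\smallsetminus\fm^2$ changes neither $c$, nor the algebra $\HH(K)$, nor the conclusion. We may thus assume $d=0$. Then $\HH_1(K)^c\subseteq K_c\cong R$ is the zeroth Fitting ideal of $\fm$, and is annihilated by $\fm$. Let $x$ be a nonzero element of this ideal. For $n\gg0$ its image is a nonzero element of the corresponding ideal of $R/\fm^n$, so that ring is a complete intersection. If $R$ were not artinian, the socle of $R/\fm^n$ would thus be $\fm^{n-1}/\fm^n$. This would give $x\in\fm^{n-1}$ for all $n\gg0$, which is impossible. Hence $R=R/\fm^n$ for $n\gg0$.
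\end{proof}

\section{Rings of residue characteristic two}
\label{Two}

In this section we assume $\chr k=2$, and prove the main result of the paper.

\begin{theorem}
\label{main}
If $\Ext^j_R(D,R)=0$ for $\edim R+\codepth R+2$ consecutive positive values of $j$, then $R$ is Gorenstein.
\end{theorem}

It is deduced from a nonvanishing theorem that does not involve $D$.

\begin{theorem}
\label{nonvanishing}
Let $M$ be an $R$-complex with finite homology.

If $\Tor^R_i(M,k)\ne0$, then $\HH_n(M\lf_RM\otimes_RK)\ne0$ for some $n\in[2i-c,2i]$.
\end{theorem}

\begin{corollary}
\label{persistent}
A finite $R$-module $M$ has finite projective dimension if $\Tor^R_n(M,M)=0$ for $\edim R+\codepth R+2$ consecutive nonnegative values of $n$.

A complex $M$ with finite homology has finite projective dimension if $\Tor^R_n(M,M)=0$ for all $n\gg0$.
\end{corollary}

\begin{proof}
If $\Tor^R_i(M,k)\neq0$, then the theorem gives $\Tor^R_n(M,M)\ne0$ for some $n$ in $[2i-c-\edim R,\,2i]$. The first hypothesis excludes this for some $i\ge0$, and the second one for all $i\gg0$.
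\end{proof}

We prepare for the proof of Theorem \ref{nonvanishing}. After a shift we may assume $\inf\HH(M)=0$, and we use the notation of \ref{model} and \ref{resolution}. The letters $v,v'$ denote elements of the chosen basis of $G$, and $S$ stands for any one of the three DG algebras in \eqref{zigzag}.

\begin{chunk}
\label{tate}
Set $\Gamma=\BZ[\sigma]/(\sigma^2-1)$. Let $U$ be the complex of free $\Gamma$-modules with one basis element $u^m$ in each degree $m\in\BZ$, and with
\[
\dd(u^m)=(1+(-1)^m\sigma)u^{m-1}.
\]
For a complex $C$ of $\Gamma$-modules set $T(C)=U\otimes_\Gamma C$.

We apply this to $C_S=G_S\otimes_SG_S$, with $\sigma(x\otimes y)=(-1)^{|x||y|}y\otimes x$. As a graded $\Gamma$-module, $C_S$ is $W\otimes_\BZ S$, where $W$ is the free abelian group on the symbols $v\otimes v'$. We say that $u^m(v\otimes v')s$ has \emph{weight} $|v|+|v'|$ and \emph{$S$-degree} $|s|$. The differential of $T(C_S)=T(W)\otimes_\BZ S$ is $\dd_0+\tau$. Here $\dd_0$ is the differential of the tensor product of $T(W)$ and $S$, with $W$ given the zero differential. The map $\tau$ comes from the differential of $G$, and strictly lowers weight. We record two of its properties.
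\begin{enumerate}[\quad\rm(a)]
\item When $S=K$ the map $\tau$ preserves $S$-degree.
\item When $S=A$ the map $\tau$ is a sum of components that raise $S$-degree by $l$ and lower weight by $l+1$, where $l\ge1$. Thus it does not decrease the number
\[
\text{weight}+2\cdot(S\text{-degree}).
\]
\end{enumerate}
Indeed, (a) holds because $B\to K$ factors through $R$. In (b) the component with $l=0$ vanishes because $G$ is minimal and $A_0=k$.
\end{chunk}

\begin{chunk}
\label{diagonal}
Write $W=W'\oplus W''$, where $W'$ is spanned by the symbols $v\otimes v$, and $W''$ by the remaining ones. The $\Gamma$-module $W''$ has a basis consisting of symbols. For $x$ in this basis set
\[
h(u^mx)=0\qquad\text{and}\qquad h(u^m\sigma x)=(-1)^{m+1}u^{m+1}x,
\]
and let $h$ vanish on $T(W')$. Then $\dd h+h\dd$ is the projection of $T(W)$ onto $T(W'')$. Extend $h$ to $T(W)\otimes_\BZ S$ as $h\otimes1$; it preserves weight and $S$-degree.

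Set $E_S=T(W')\otimes_\BZ S$, and let $\iota$ and $\pi$ be the inclusion into $T(C_S)$ and the projection from it. The perturbation lemma \ref{perturbation} provides a differential $\delta$ on $E_S$ and a morphism of complexes $\iota'\colon E_S\to T(C_S)$, given by
\begin{equation}
\label{formulas}
\iota'=\sum_{r\ge0}(-h\tau)^r\iota\qquad\text{and}\qquad\delta=\dd_0+\pi\tau\iota'.
\end{equation}
These formulas are natural in $S$.

We say that $u^m(v\otimes v)s$ has \emph{level} $|v|$, which is half of its weight. Write $\delta=\sum_{l\ge0}\delta_l$, where $\delta_l$ lowers level by $l$; then $\delta_0=\dd_0$. The filtration by level defines a spectral sequence with first page $\HH(E_S,\delta_0)$ and differentials $\sd^j$ that lower level by $j$.
\end{chunk}

\begin{chunk}
\label{order}
If $|v|=i$, then $\sigma$ acts on $v\otimes v$ by $(-1)^i$. When $m\not\equiv i\pmod2$, the elements $u^{m+1}(v\otimes v)$ and $u^m(v\otimes v)$ therefore span a copy of the complex $\BZ\xrightarrow{2}\BZ$, and $T(W')$ is the direct sum of these copies. Define the \emph{order} of $u^m(v\otimes v)s$ to be
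\[
|s|\quad\text{if } m\not\equiv i\pmod 2,\qquad\text{and}\qquad |s|+1\quad\text{if } m\equiv i\pmod2.
\]
The differential $\delta_0$ lowers order by $1$, so $\HH(E_S,\delta_0)$ is graded by order. Note that
\begin{equation}
\label{parity}
\text{degree}\equiv\text{level}+\text{order}+1\pmod 2.
\end{equation}
As $T(W')$ is a direct sum of bounded complexes of free abelian groups, the maps in \eqref{zigzag} induce isomorphisms of first pages, and these preserve order. They thus identify the three spectral sequences.
\end{chunk}

\begin{proposition}
\label{degeneration}
For every $j\ge1$ one has $\sd^j=0$.
\end{proposition}

\begin{proof}
By induction we may assume $\sd^l=0$ for $1\le l<j$, so that $\sd^j$ is an endomorphism of the first page.

Take $S=K$ and $l\ge1$. By \ref{tate}(a) and \eqref{formulas} the map $\delta_l$ preserves $S$-degree, so it raises order by at most $1$. By \eqref{parity} it changes order by a number congruent to $l-1$ modulo $2$. Thus it raises order by at most $l-1$. Lemma \ref{bounds}(1) shows that
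\begin{equation}
\label{upper}
\sd^j\text{ raises order by at most }j-1.
\end{equation}

Now take $S=A$. Since $2=0$ in $A$, the map $\delta_0$ is induced by the differential of $A$ alone, and so lowers $S$-degree by $1$. The first page is the direct sum of the spaces $u^m(v\otimes v)\HH_e(A)$. By \ref{tate}(b) and \eqref{formulas}, for $l\ge1$ the map $\delta_l$ raises $S$-degree by at least $l$. Lemma \ref{bounds}(2) shows that $\sd^j$ raises $S$-degree by at least $j$.

Consider a class in $u^m(v\otimes v)\HH_e(A)$ with $m\not\equiv|v|\pmod 2$; it has order $e$. Every component of its image under $\sd^j$ has $S$-degree at least $e+j$, and hence order at least $e+j$. In view of \eqref{upper}, the image is zero. Finally, as $2=0$ in $A$, the substitution $u^m\mapsto u^{m+1}$ commutes with $\dd_0$, $\tau$, $h$, $\iota$, and $\pi$, hence with $\sd^j$. Thus $\sd^j$ vanishes also when $m\equiv|v|\pmod 2$.
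\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{nonvanishing}}]
Set $C=C_A$. By \ref{resolution}, it suffices to derive a contradiction from the assumption that $\HH_n(C)=0$ for all $n\in[2i-c,2i]$.

Choose a basis element $v$ of degree $i$. By Proposition \ref{degeneration} and Lemma \ref{bounds}(2), the $\delta_0$-cycle $u^0(v\otimes v)$ extends to a cycle of $E_A$ of degree $2i$, whose component of level $i-l$ has $S$-degree at least $l$. Its image under $\iota'$ is a cycle
\[
z=\sum_m u^mz_m\in T(C),\qquad z_m\in C_{2i-m}.
\]
The part of $z$ of weight $2i$ is $u^0(v\otimes v)$, and all other components have smaller weight. By \ref{tate}(b), a component of weight $a$ and $S$-degree $e$ satisfies $a+2e\ge2i$. Since $e\le c$, this gives $a+e\ge2i-c$. Also, $e=0$ forces $a=2i$. Thus
\[
z_m=0\quad\text{for } m>c\qquad\text{and}\qquad z_0\equiv v\otimes v\pmod{\fa C}.
\]

As $z$ is a cycle, $\dd z_m=(1+\sigma)z_{m+1}$ holds for all $m$. Set $y_{c+1}=0$. For $m=c,\dots,0$ we find $y_m\in C_{2i-m+1}$ with
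\[
z_m=\dd y_m+(1+\sigma)y_{m+1}.
\]
Indeed, once $y_{m+1}$ has been chosen, $z_m+(1+\sigma)y_{m+1}$ is a cycle in $C_{2i-m}$, because $(1+\sigma)^2=0$; by assumption it is a boundary.

Since $\dd C\subseteq\fa C$, the equation for $m=0$ shows that $v\otimes v$ lies in the image of $1+\sigma$ on $C/\fa C=W\otimes_\BZ k$. However, the coefficient of $v\otimes v$ in every element of this image is zero. This is the desired contradiction.
\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{main}}]
We have $\edim R+\codepth R+2=2c+d+2$, so the range of vanishing contains an interval $[2i-2c,\,2i+d]$ with $i>c$. Lemma \ref{duality} gives $\HH_n(D\lf_RD\otimes_RK)=0$ for all $n\in[2i-c,2i]$. Theorem \ref{nonvanishing} then gives $\Tor^R_i(D,k)=0$. As $i>\sup\HH(D)$, the minimal free resolution of $D$ is bounded, so $R$ is Gorenstein by \ref{dualizing}.
\end{proof}

\section{Short DG algebras}
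\label{Short}

This section contains the part of the argument that is needed when $\chr k\ne2$. We say that a DG algebra $A$ is \emph{short} if it is of one of the following types.
\begin{enumerate}[\quad\rm(I)]
\item $A$ is an artinian local ring with residue field $k$, concentrated in degree $0$, and its maximal ideal $\fa$ satisfies $\fa^4=0$.
\item $A$ has finite rank over $A_0=k$, one has $A_{>4}=0$ and $\dd(A_4)=0$, and $\fa=A_{\ge1}$ satisfies $\dd(\fa)\subseteq\fa^2$ and $\fa^4=0$.
\end{enumerate}
We write $P^A_k(t)$ for the Hilbert series of $\Tor^A(k,k)$, and set
\[
H_A(t)=\sum_{r,e}(-1)^r\rank_k(\fa^r/\fa^{r+1})_e\,t^{r+e}.
\]

Let $F$ be a semifree DG $A$-module with $\dd F\subseteq\fa F$, having $b_i<\infty$ basis elements of degree $i\ge0$ and none of negative degree. Set $N=F\otimes_AF$ and $P(t)=\sum b_it^i$.

\begin{theorem}
\label{divisibility}
Assume that $A$ is short, $\chr k\ne2$, and $P^A_k(t)$ has radius of convergence less than $1$. Assume that $F$, $N$, $\Hom_A(F,F)$, and $\Hom_A(F,A)$ have bounded homology.

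If $P(t)$ is not a polynomial, then $H_A(t)$ is divisible in $\BZ[t]$ by $q(t)^2q(-t^2)$, for some $q(t)\in\BZ[t]$ that has $q(0)=1$ and a root in $(0,1]$.
\end{theorem}

The hypotheses of the theorem are in force for the rest of the section, and tensor products are taken over $A$. Fix $s\ge1$ such that $\HH_n(F)$, $\HH_n(N)$, $\Ext^n_A(F,F)$, and $\Ext^n_A(F,A)$ vanish for $n\ge s$.

Let $F^{<i}$ be the DG submodule spanned by the basis elements of degree less than $i$, and set $F^{\ge i}=F/F^{<i}$. Note that $F^{<i}$ has a finite filtration with subquotients $\Sigma^aA$, where $0\le a<i$. Set
\[
X_{ij}=F^{\ge i}\otimes F^{\ge j}\qquad\text{and}\qquad Y_{ij}=F^{<i}\otimes F^{<j}.
\]
On all these DG modules the differential maps $\fa^r(-)$ into $\fa^{r+1}(-)$.

\begin{lemma}
\label{summands}
There is an integer $n_0$ such that, for $n\ge n_0$, no $X_{ij}$ has $\Sigma^nk$ as a direct summand in the derived category of $A$.
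\end{lemma}

\begin{proof}
For $p\ge s$ the functor $\Ext^p_A(F,-)$ vanishes on $F$ and on $F^{<i}$, hence on $F^{\ge i}$. It therefore vanishes on $F^{<i}\otimes F$ and on $F^{\ge i}\otimes F^{<j}$. The kernel of $N\to X_{ij}$ is an extension of the last two DG modules, so
\[
\Ext^p_A(F,X_{ij})\cong\Ext^p_A(F,N)\quad\text{for } p\ge s.
\]
Let $\ell$ be the length of $\HH(N)$. As $\Ext^p_A(F,\Sigma^ak)$ has length $b_{p+a}$, the length of $\Ext^p_A(F,N)$ is at most $\ell\max_{0\le a<s}b_{p+a}$. If $\Sigma^nk$ is a summand of $X_{ij}$ and $n\ge s$, then we obtain
\[
b_{p+n}\le\ell\max_{0\le a<s}b_{p+a}\quad\text{for all } p\ge s.
\]
By induction this gives $\limsup_p b_p^{1/p}\le\ell^{1/(n-s+1)}$.

If the lemma fails, then $n$ can be taken arbitrarily large, so $P(t)$ converges for $|t|<1$. On the other hand, the Hilbert series of $\Tor^A(X_{ij},k)$ is bounded coefficientwise by $P(t)^2$. A summand $\Sigma^nk$ thus gives a coefficientwise bound $t^nP^A_k(t)\preccurlyeq P(t)^2$, contrary to the hypothesis on $P^A_k(t)$.
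\end{proof}

The exact sequences
\begin{gather*}
0\to F^{<i}\otimes F^{\ge j}\to F\otimes F^{\ge j}\to X_{ij}\to0\\
0\to Y_{ij}\to F^{<i}\otimes F\to F^{<i}\otimes F^{\ge j}\to0
\end{gather*}
define a morphism $X_{ij}\to\Sigma^2Y_{ij}$ in the derived category. Up to sign, it induces the composition of connecting maps $\Delta\colon\HH_n(X_{ij})\to\HH_{n-2}(Y_{ij})$.

\begin{lemma}
\label{socle}
Assume $i,j>s$ and $n\ge i+j\ge n_0$.

The map $\Delta$ is bijective. If $x\in X_{ij}$ is a cycle of degree $n$ and $\Delta[x]$ is represented by an element of $\fa^3Y_{ij}$, then $x\in\fa X_{ij}$.
\end{lemma}

\begin{proof}
The homology of $F^{<i}\otimes F$ vanishes in degrees $\ge s+i-1$. By symmetry and the choice of $s$, that of $F\otimes F^{\ge j}$ vanishes in degrees $\ge s+j$. Thus both connecting maps are bijective. As $X_{ij}$ is zero in degrees below $i+j$, it is isomorphic in the derived category to the soft truncation of $\Sigma^2Y_{ij}$ in degrees $\ge i+j$.

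An element of $\fa^3Y_{ij}$ is a cycle annihilated by $\fa$. One that represents $\Delta[x]$ therefore defines a morphism $\Sigma^nk\to X_{ij}$ taking the generator to $\pm[x]$. If $x\notin\fa X_{ij}$, then its composition with a suitable map $X_{ij}\to X_{ij}/\fa X_{ij}\to\Sigma^nk$ is an isomorphism. This contradicts Lemma \ref{summands}.
\end{proof}

\begin{proposition}
\label{linear}
Let $C$ denote $F$ or $N$. For $w\gg0$ the differential of $C$ induces an exact sequence
\[
0\to(C/\fa C)_w\to(\fa C/\fa^2C)_{w-1}\to(\fa^2C/\fa^3C)_{w-2}\to(\fa^3C)_{w-3}\to0.
\]
\end{proposition}

\begin{proof}
Set $V=F/\fa F$, so that $N/\fa N=V\otimes_kV$.

\begin{step}
\label{bottom}
If $n\gg0$, $x\in C_n$, and $\dd x\in\fa^2C$, then $x\in\fa C$.
\end{step}

First take $C=N$ and $n\ge n_0$. Write the residue of $x$ as $\sum_{i+j=n}x_{ij}$, with $x_{ij}\in V_i\otimes_kV_j$. We claim that $x_{ij}=0$ when $i,j>s$. The image of $x$ in $X_{ij}$ is a cycle, as it has the lowest possible degree. To compute $\Delta$ on it, take the image of $x$ in $F\otimes F^{\ge j}$. Its boundary lies in $\fa^2(F^{<i}\otimes F^{\ge j})$, so lifts to an element $y\in\fa^2(F^{<i}\otimes F)$, and then $\dd y\in\fa^3Y_{ij}$. The claim now follows from Lemma \ref{socle}.

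If $x\in F_n$ has $\dd x\in\fa^2F$, then the claim applies to $x\otimes x$. This settles the case $C=F$.

Return to $C=N$, and suppose $x\notin\fa N$. By the claim and symmetry, $x_{ij}\ne0$ for some $i\le s$; choose the largest such $i$. Consider the component of the residue of $\dd x$ in $V_i\otimes_k(\fa F/\fa^2F)$. Apart from $x_{ij}$, only terms $x_{i'j'}$ with $i'>i$ can contribute to it, through coefficients in $A_{i'-i-1}$. If such a term is nonzero, then $i'\ge n-s$, so these coefficients vanish for $n\gg0$. Thus $1\otimes\dd$ maps $x_{ij}$ to zero in $V_i\otimes_k(\fa F/\fa^2F)$. As $j\ge n-s$, this contradicts the case $C=F$.

\begin{step}
\label{top}
If $n\gg0$, then $(\fa^3C)_n\subseteq\dd(\fa^2C)$.
\end{step}

Let $v$ be a basis element of $F$ of large degree, and let $a\in\fa^3$ be a nonzero element of degree $e$. Set $i=j=|v|+1$ and $z=v\otimes av\in\fa^3Y_{ij}$. By Lemma \ref{socle}, $[z]=\Delta[x]$ for some cycle $x\in\fa X_{ij}$. Computing $\Delta[x]$ from a lifting of $x$ to $\fa(F\otimes F^{\ge j})$, we get
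\[
z=\dd y+\dd y'\qquad\text{with } y\in\fa^2(F^{<i}\otimes F)\text{ and } y'\in Y_{ij}.
\]
The element $y'$ has degree $2|v|+e+1$, so its coefficients lie in $A_{>e}$. In type (I) they are zero. In type (II) we have $e\ge3$, so they lie in $A_4$, which is annihilated by $\dd$ and by $\fa$. In both cases $z=\dd y$. Taking the coefficient of $v$ defines a morphism $F^{<i}\to\Sigma^{|v|}A$. Applying it to the first tensor factor we get $av\in\dd(\fa^2F)$. This settles the case $C=F$.

For $C=N$ it suffices, by symmetry, to treat elements $v\otimes av'$ of degree $n$, where $v,v'$ are basis elements, $|v|\le n/2$, and $a\in\fa^3$. We use induction on $|v|$. As $av'$ has degree at least $n/2$, it is equal to $\dd y$ for some $y\in\fa^2F$. Up to sign, $v\otimes av'$ differs from $\dd(v\otimes y)$ by $\dd v\otimes y$. The latter is a sum of elements of the same form whose first factors have smaller degree.

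\begin{step}
The sequence is exact at its two middle terms.
\end{step}

Let $y\in C_n$ with $n\gg0$, and recall that $\HH_n(C)=0$. If $y\in\fa^2C$ and $\dd y=0$, then $y=\dd x$, and $x\in\fa C$ by Step \ref{bottom}. If $y\in\fa C$ and $\dd y\in\fa^3C$, then Step \ref{top} gives $\dd y=\dd y'$ with $y'\in\fa^2C$, and $y-y'$ is a boundary.
\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{divisibility}}]
Set $H=H_A(t)$. The Euler characteristics of the sequences in Proposition \ref{linear} are the coefficients of $t^w$ in $P(t)H$ and $P(t)^2H$. For $C=N$ the sequence splits into eigenspaces for the involution $x\otimes y\mapsto(-1)^{|x||y|}y\otimes x$. On $V\otimes_kV$ the Hilbert series of the two eigenspaces differ by $\sum(-1)^ib_it^{2i}$. We conclude that
\[
P(t)H,\qquad P(t)^2H,\qquad P(-t^2)H
\]
are polynomials.

Thus $P(t)$ is rational. Its coefficients are nonnegative integers and it is not a polynomial, so its radius of convergence $\rho$ lies in $(0,1]$ and is a pole. As $H(0)=1$, there is an irreducible factor $q(t)\in\BZ[t]$ of $H$ with $q(\rho)=0$ and $q(0)=1$. Every root of $q(t)$ is a pole of $P(t)$, so $q(t)^2$ divides $H$. The roots of $q(-t^2)$ are simple and are poles of $P(-t^2)$, so $q(-t^2)$ divides $H$.

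It remains to show that $q(t)$ does not divide $q(-t^2)$. If it did, then $-\rho^2$ would be a root of $q(t)$, hence a pole of $P(t)$. This forces $\rho=1$ and $q(t)=1-t$, which does not have $-1$ as a root.
\end{proof}

\section{Rings of small codepth and rings with short reductions}
\label{Small}

In this section $k$ has arbitrary characteristic, and $R$ satisfies one of the following conditions.
\begin{enumerate}[\quad\rm(I)]
\item $\fm^4\subseteq(\bsf)$ for some $R$-regular sequence $\bsf$.
\item $\codepth R\le4$.
\end{enumerate}

\begin{theorem}
\label{small}
If $\Ext^i_R(D,R)=0$ for all $i\gg0$, then $R$ is Gorenstein.
\end{theorem}

In view of \ref{dualizing} and Lemma \ref{duality}, this is the case $M=D$ of the next result.

\begin{theorem}
\label{general}
Let $M$ be an $R$-complex with finite homology.

If $\Tor^R_i(M,M)=0=\Ext^i_R(M,M\oplus R)$ for all $i\gg0$, then $M$ has finite projective dimension.
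\end{theorem}

\begin{proof}
When $\chr k=2$ use Corollary \ref{persistent}. When $R$ is a complete intersection, the vanishing of Tor suffices by a theorem of Avramov and Buchweitz \cite{AB}; see \cite[\S1]{AINS} for the passage to complexes. We assume that neither case occurs, that $\inf\HH(M)=0$, and that $M$ has infinite projective dimension, and we derive a contradiction.

In case (I) set $A=R/(\bsf)$, and let $F$ be the base change to $A$ of a minimal free resolution of $M$. In case (II) take $A$ from \ref{model} and set $F=G_A$. Here $\fa^4=A_1^4$. This is zero for degree reasons when $c\le3$, and by Lemma \ref{wiebe} when $c=4$. Thus $A$ is short in both cases. The four complexes in Theorem \ref{divisibility} have bounded homology: in case (I) because $A$ has finite projective dimension over $R$, and in case (II) by \ref{resolution}. The series $P(t)$ is the Poincar\'e series of $M$, so it is not a polynomial.

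The same construction, applied to $k$ in place of $M$, gives a DG $A$-module with homology of finite length and with Poincar\'e series $P^R_k(t)$. Hence $P^R_k(t)$ is bounded coefficientwise by a polynomial multiple of $P^A_k(t)$. Since $R$ is not a complete intersection, $P^R_k(t)$ has radius of convergence less than $1$ by a theorem of Avramov, cf.\ \cite[\S8.2]{Av}. The same then holds for $P^A_k(t)$.

Theorem \ref{divisibility} now gives a divisor $q(t)^2q(-t^2)$ of $H=H_A(t)$, of degree $4\deg q\ge4$. In case (I) we have $\deg H\le3$, a contradiction.

In case (II) we have $(\fa^r)_e=0$ unless $r\le e\le4$ and $r\le3$. Thus $\deg H\le7$, and the coefficients of $t$, $t^2$, $t^3$, and $t^7$ in $H$ are, respectively,
\begin{equation}
\label{signs}
0,\qquad-\rank_kA_1,\qquad-\rank_k(\fa/\fa^2)_2,\qquad-\rank_k(\fa^3)_4.
\end{equation}
It follows that $q(t)=1-\beta t$ for an integer $\beta\ge1$. Furthermore, $H(-1)$ is the Euler characteristic of $A$. This is the alternating sum of the Betti numbers of $R$ over $Q$, which is zero because $I\ne0$. Therefore
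\[
H=(1-\beta t)^2(1+\beta t^2)(1+t)(1+ft+gt^2)\qquad\text{with } f,g\in\BZ.
\]
The product of the first three factors is
\[
1-(2\beta-1)t+(\beta^2-\beta)t^2-(\beta^2-\beta)t^3+(\beta^3-2\beta^2)t^4+\beta^3t^5.
\]
Comparing the coefficients of $t$ and $t^7$ with \eqref{signs}, we get $f=2\beta-1$ and $g\le0$. The coefficient of $t^3$ in $H$ is then
\[
2\beta(\beta-1)^2-(2\beta-1)g.
\]
It is not positive by \eqref{signs}, so $\beta=1$ and $g=0$. Thus $H=(1-t^2)(1-t^4)$, and hence $\rank_kA_1=1$. This means that $I$ is principal, so $R$ is a complete intersection, a contradiction.
\end{proof}

\section{Consequences for Tachikawa's conjecture}
\label{Tachikawa}

Tachikawa's first conjecture \cite{Ta} predicts that an algebra $\Lambda$ of finite rank over a field $k$ is selfinjective when $\Ext^i_\Lambda(\Hom_k(\Lambda,k),\Lambda)=0$ for all $i>0$. If $\Lambda$ is commutative and local, then $\Hom_k(\Lambda,k)$ is its dualizing module, and Theorems \ref{main} and \ref{small} specialize as follows.

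\begin{corollary}
Let $(\Lambda,\fm)$ be a commutative local algebra of finite rank over a field $k$, and set $E^i=\Ext^i_\Lambda(\Hom_k(\Lambda,k),\Lambda)$. Each of the following conditions implies that $\Lambda$ is selfinjective.
\begin{enumerate}[\quad\rm(1)]
\item $\chr k=2$, and $E^i=0$ for $2\edim\Lambda+2$ consecutive positive values of $i$.
\item $\edim\Lambda\le4$ or $\fm^4=0$, and $E^i=0$ for all $i\gg0$.\qed
\end{enumerate}
\end{corollary}

In particular, Tachikawa's first conjecture holds for all commutative algebras of finite rank over fields of characteristic $2$. This contrasts with the non-commutative case. The preprint \cite{O} gives a counterexample to the Auslander-Reiten conjecture over a field of characteristic $2$, and by Enomoto and Marczinzik \cite{EM} this implies that Tachikawa's first conjecture fails over that field.

Our methods stop at the cases listed above. The Tate construction is acyclic when $2$ is invertible, and the proof of Proposition \ref{linear} depends on the equality $\fa^4=0$. A commutative artinian counterexample, if one exists, has residue characteristic other than $2$, embedding dimension at least $5$, and $\fm^4\ne0$.

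\appendix

\section{Perturbations and spectral sequences}

We state the perturbation lemma in the form used in Section \ref{Two}; see \cite{Cr} for a proof.

\begin{chunk}
\label{perturbation}
Let $(C,\dd_0)$ be a complex and $E$ a direct summand of it, with inclusion $\iota$ and projection $\pi$. Let $h$ be a map of degree $1$ with $\dd_0h+h\dd_0=1-\iota\pi$, $h^2=0$, $h\iota=0$, and $\pi h=0$. Let $\tau$ be a map of degree $-1$ such that $(\dd_0+\tau)^2=0$ and $h\tau$ is locally nilpotent. Set $\iota'=\sum_{r\ge0}(-h\tau)^r\iota$.

Then $\delta=\dd_0+\pi\tau\iota'$ is a differential on $E$, and $\iota'\colon(E,\delta)\to(C,\dd_0+\tau)$ is a morphism of complexes.
\end{chunk}

For the last lemma, let $E$ be a complex whose underlying graded group has two further gradings, $E=\bigoplus_{i\ge0,\,e}E_{i,e}$. Assume that its differential is $\delta=\sum_{l\ge0}\delta_l$, where $\delta_l$ lowers $i$ by $l$ and $\delta_0(E_{i,e})\subseteq E_{i,e-1}$. Let $\sd^l$ be the differentials in the spectral sequence of the filtration by $i$, whose first page is $\HH(E,\delta_0)$.

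\begin{lemma}
\label{bounds}
Assume $\sd^l=0$ for $1\le l<j$.
\begin{enumerate}[\quad\rm(1)]
\item If each $\delta_l$ with $l\ge1$ raises $e$ by at most $l-1$, then $\sd^j$ raises $e$ by at most $j-1$.
\item If each $\delta_l$ with $l\ge1$ raises $e$ by at least $l$, then $\sd^j$ raises $e$ by at least $j$. If, in addition, $\sd^l=0$ for all $l\ge1$, then every $\delta_0$-cycle $z_0\in E_{i,e}$ extends to a $\delta$-cycle $z_0+\dots+z_i$ with $z_l\in\bigoplus_{e'\ge e+l}E_{i-l,e'}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $z_0\in E_{i,e}$ be a $\delta_0$-cycle. Suppose that $l\le j$ and that $z_1,\dots,z_{l-1}$ have been chosen, with $z_n$ in $\bigoplus_{e'}E_{i-n,e'}$, so that $\delta(z_0+\dots+z_{l-1})$ has no component with first index greater than $i-l$. The element
\[
w_l=\sum_{n=1}^l\delta_nz_{l-n}
\]
is a $\delta_0$-cycle that represents $\sd^l[z_0]$. The $l$th page is equal to the first one. Hence, if $\sd^l=0$, then $w_l=-\delta_0z_l$ for some $z_l$, and the construction continues.

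In case (1), assume inductively that the components of each $z_n$ have second index at most $e+n$. Those of $w_l$ then have second index at most $e+l-1$. As $\delta_0$ is homogeneous, $z_l$ can be chosen with second indices at most $e+l$. In case (2) the same induction gives the lower bound $e+l$ for both $w_l$ and $z_l$. The bounds on $\sd^j$ follow by taking $l=j$. If all the $\sd^l$ vanish, then the construction ends with a cycle at $l=i$.
\end{proof}

\end{document}
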